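\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ag}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Test functions on the polydisk]{Finitely many test functions cannot describe Schur functions on the polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the disk and the bidisk, the coordinate functions suffice to decompose every Schur function into positive kernels. We show that in three or more variables no finite list of bounded holomorphic functions does this, even if matrix values, arbitrary boundary behavior and arbitrary constants are allowed. Given such a list, we construct a sequence on which bounded holomorphic functions take arbitrary bounded values, but on which every function with a decomposition reaches its supremum norm.
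\end{abstract}

\maketitle

\section{Introduction}

Write $H^\infty(\D^d)$ for the bounded holomorphic functions on the polydisk, and call the elements of its closed unit ball \emph{Schur functions}. For $d\le 2$, a function $g$ is a Schur function exactly when
\begin{equation}\label{agler}
1-g(z)\overline{g(\zeta)}=\sum_{j=1}^d(1-z_j\bar\zeta_j)\Gamma_j(z,\zeta)
\end{equation}
for some positive semi-definite kernels $\Gamma_j$. This goes back to Pick for $d=1$ and is Agler's theorem \cite{Ag} for $d=2$. Transfer function realizations and the solution of finite interpolation problems both follow from it \cite{AM02}.

For $d\ge3$ there are Schur functions which do not satisfy \eqref{agler} \cite{Va}. Grinshpan, Kaliuzhnyi-Verbovetskyi, Vinnikov and Woerdeman \cite{GKVW} found a substitute in which the weights are products of $d-1$ of the factors $1-z_j\bar\zeta_j$. Knese \cite{Kn} refined it to a splitting of the Pick kernel into two parts with complementary shift invariance. These formulas hold for all Schur functions. However, their weights do not have the form $1-\psi(z)\overline{\psi(\zeta)}$ on which Agler's realization and interpolation theorems rest.

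The usual way to keep that form is to supplement the coordinates by further \emph{test functions}; see \cite{AT,BB,BG,DM}. One then asks for an identity
\begin{multline}\label{testdecomp}
C^2-g(z)\overline{g(\zeta)}=\sum_{j=1}^d(1-z_j\bar\zeta_j)\Gamma_j(z,\zeta)\\
+\sum_i H_i(z)\big(I-\Psi(z)\Psi(\zeta)^*\big)H_i(\zeta)^*.
\end{multline}
Here $C$ is a constant, $\Psi$ is a fixed matrix function, the $\Gamma_j$ are positive semi-definite and holomorphic in $z$, the $H_i$ are holomorphic rows, and the series converges locally uniformly. We shall prove that no choice of $\Psi$ works, and that every choice fails in an extreme way.

We need a definition to state this. A \emph{strict tuple} is a commuting tuple of Hilbert space operators, each of norm less than one. Holomorphic functions on $\D^d$ act on strict $d$-tuples through their power series.

\begin{definition}
A \emph{test function} is a holomorphic map $\Psi$ from $\D^d$ to the contractive $s\times s$ matrices, for some finite $s$. For holomorphic $g:\D^d\to\C$ put
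\[
\|g\|_\Psi=\sup\{\|g(T)\|: T\text{ is a strict $d$-tuple with }\|\Psi(T)\|\le1\},
\]
and let $H^\infty_\Psi$ consist of the $g$ with $\|g\|_\Psi<\infty$. For $\Psi=0$ this is the \emph{Agler norm}, written $\|g\|_\Ag$.
\end{definition}

Any finite family of scalar or rectangular matrix functions can be merged into one $\Psi$, by taking a direct sum and padding with zeros. We have $\|g\|_\infty\le\|g\|_\Psi\le\|g\|_\Ag$, and \eqref{testdecomp} implies $\|g\|_\Psi\le C$ (Lemma \ref{lem-hered}). Nothing is assumed about $\Psi$ at the boundary.

\begin{theorem}\label{mainthm}
Let $d\ge3$, let $\Psi$ be a test function on $\D^d$, and let $\eps>0$. There is a sequence $(\lambda_i)$ in $\D^d$ with the following two properties.
\begin{enumerate}
\item For every bounded sequence $(w_i)$ there is $f\in H^\infty(\D^d)$ with $f(\lambda_i)=w_i$ for all $i$ and $\|f\|_\infty\le(1+\eps)\sup_i|w_i|$.
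\item For every $g\in H^\infty_\Psi$,
\[
\limsup_{i\to\infty}|g(\lambda_i)|=\|g\|_\infty.
\]
\end{enumerate}
\end{theorem}

So the same sequence is interpolating for $H^\infty(\D^d)$ and dominating for $H^\infty_\Psi$. This rules out the natural ways of weakening \eqref{testdecomp}.

\begin{corollary}\label{maincor}
Let $d\ge3$ and let $\Psi$ be a test function on $\D^d$.
\begin{enumerate}
\item There is a Schur function $f\not\equiv0$ whose zero set is a set of uniqueness for $H^\infty_\Psi$. In particular, no nonzero holomorphic multiple of $f$ satisfies \eqref{testdecomp} for any $C$, and $f$ is not a quotient of elements of $H^\infty_\Psi$.
\item For each $\eps>0$, some Schur function has uniform distance at least $1-\eps$ from $H^\infty_\Psi$.
\item For each $C$ there is a finite interpolation problem which has a Schur solution but no solution with $\|g\|_\Psi\le C$. There is also a polynomial $p$ with $\|p\|_\Psi>C\|p\|_\infty$.
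\end{enumerate}
\end{corollary}

For $d\le2$, And\^o's theorem \cite{An} gives $\|g\|_\Ag=\|g\|_\infty$, so the restriction on $d$ is needed. Finiteness is needed too: a uniformly convergent sequence of scalar test functions can recover the supremum norm (Lemma \ref{lem-infinite}).

The closest earlier results concern the Agler norm. Whether it is equivalent to the supremum norm for $d=3$ is the long-standing question of von Neumann's inequality up to a constant. Hartz \cite{Ha23} proved equivalence for homogeneous polynomials in three variables, and a logarithmic bound in general. The recent preprint \cite{VN} states that no constant works. That statement is the case $\Psi=0$ of the last assertion of Corollary \ref{maincor}; we do not use it.

For general test functions, Biswas \cite{Bi} shows under additional hypotheses that only the disk and the bidisk have a Schur class generated exactly by finitely many scalar test functions. Dritschel \cite{Dr} recasts the product weights of \cite{GKVW} by means of auxiliary matrix valued test functions. Corollary \ref{maincor} shows that for $d\ge3$ finitely many holomorphic contractive matrix functions cannot take the place of those weights. For background on interpolating sequences in the polydisk see \cite{AM01,BCL}.

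Theorem \ref{mainthm} is assembled from copies of a finite configuration in the tridisk.

\begin{theorem}\label{finitethm}
Let $\Psi$ be a test function on $\D^3$ and let $0<\eps<1$. There are a finite set $\Lambda\subset\D^3$, a probability measure $\nu$ on $\Lambda$, and functions $F_\lambda\in H^\infty(\D^3)$, $\lambda\in\Lambda$, such that
\begin{enumerate}
\item[(a)] $\sum_\lambda|F_\lambda|\le1$ on $\D^3$, and $F_\lambda(\lambda)\ge1-\eps$ for each $\lambda$;
\item[(b)] $\sum_\lambda|F_\lambda(z)|\le\eps$ whenever $\max_c|z_c|\le1-\eps$;
\item[(c)] $|g(0)-\int g\,d\nu|\le\eps\|g\|_\Psi$ for all $g\in H^\infty_\Psi$.
\end{enumerate}
\end{theorem}

The set $\Lambda$ is made of many sparse lattices, each with its own scale in each coordinate. The proof uses a majority vote among the three coordinates twice. The first vote produces a Hilbert space norm which gives (c) for the Agler norm. The second decides which of two overlapping peak functions must give way, and this gives (a). Between these steps we show that near almost every point of the circle in the first variable, the constraint $\|\Psi(T)\|\le1$ becomes vacuous.

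\section{The measure $\mu$}

In Sections 2--6 we work on $\D^3$, and the letters $a,c$ denote coordinates in $\{1,2,3\}$. Vectors are multiplied coordinatewise. Lebesgue measure $|\cdot|$ on tori, and arc distance on $\T$, are normalized so that $\T$ has length one. We fix a sufficiently large integer $n$ and put
\[
K=n^{15},\qquad J=\{1,\dots,n^8\}^3,\qquad |J|=n^{24}.
\]

The first lemma is a known construction of permutations with short common subsequences; see \cite{BBH}.

\begin{lemma}\label{lem-orders}
There are bijections $\pi_1,\pi_2,\pi_3:J\to\{1,\dots,n^{24}\}$ such that a subset of $J$ on which two of them induce the same order has at most $n^8$ elements.
\end{lemma}

\begin{proof}
Rank $j=(j_1,j_2,j_3)$ according to the lexicographic order of
\[
(j_1,j_2,j_3),\qquad(-j_1,-j_2,j_3),\qquad(-j_1,j_2,-j_3),
\]
respectively. Two of these sign patterns agree in exactly one position $i$. The corresponding orders agree on a pair of distinct elements only if that pair first differs in position $i$. So the elements of the subset have distinct $i$-th entries.
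\end{proof}

For $j\in J$ define scales and windows
\[
M_{j,c}=n^{17\pi_c(j)},\qquad W_{j,c}=[M_{j,c}/K,\;nM_{j,c}].
\]
Since $nK<n^{17}$, for fixed $c$ the windows are disjoint and lie in the order given by $\pi_c$. Write $|M_j|=M_{j,1}M_{j,2}M_{j,3}$. For a subgroup $G\subset\T^3$ let $G^\perp=\{\al\in\Z^3:\zeta^\al=1\text{ for all }\zeta\in G\}$.

\begin{lemma}\label{lem-group}
For each $j$ there is a finite subgroup $G_j\subset\T^3$ such that
\begin{enumerate}
\item[(i)] $G_j$ has at most $2n^{-28}|M_j|$ elements;
\item[(ii)] $\max_cM_{j,c}\dist(\zeta_c,\zeta'_c)>2n$ for distinct $\zeta,\zeta'\in G_j$;
\item[(iii)] if $\al\in G_j^\perp$, and for some $a$ we have $|\al_a|\le nM_{j,a}$ and $|\al_c|\le2M_{j,c}/K$ for both $c\ne a$, then $\al=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Drop the index $j$. Take a prime $q$ between $n^{-28}|M|$ and $2n^{-28}|M|$. Then $q\ge n^6M_c$ for each $c$. Choose $v\in(\Z/q\Z)^3$ uniformly at random, and let $G$ be generated by $(e^{2\pi iv_c/q})_c$.

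At most $225n^{-29}|M|$ nonzero vectors $\al$ satisfy the size conditions in (iii). Each is nonzero modulo $q$, so it lies in $G^\perp$ with probability $1/q$. Thus (iii) fails with probability at most $225/n$.

For $x\not\equiv0$ the vector $xv$ is uniformly distributed. The probability that $\dist(e^{2\pi ixv_c/q},1)\le2n/M_c$ for all $c$ is therefore at most $\prod_c(5n/M_c)$. Summing over $x$, (ii) fails with probability at most $250n^{-25}$. Hence some $v$ works.
\end{proof}

Let $r_j=(e^{-1/M_{j,c}})_c\in\D^3$. Given rotations $\tau_j\in\T^3$, let $\mu_j$ be the uniform probability measure on the finite set $r_j\tau_jG_j$, and set
\[
\mu=\frac1{|J|}\sum_{j\in J}\mu_j.
\]

\section{A norm that decreases under shifts}

Functions of finite Agler norm have an approximate mean value property with respect to $\mu$.

\begin{prop}\label{prop-mean}
For every choice of the rotations $\tau_j$ and every $g$ with $\|g\|_\Ag<\infty$,
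\[
\Big|g(0)-\int g\,d\mu\Big|\le5n^{-1/2}\|g\|_\Ag.
\]
\end{prop}

We need some notation. Fix $j$ and suppress it from $M_{j,c}$ and $r_{j,c}$. Write $\|\cdot\|_j$ for the norm in $L^2(\mu_j)$. For $\al\in\Z_+^3$ let
\[
u_c(\al)=\min\{1,\max\{0,K\al_c/M_c-1\}\},
\]
and let $\theta_j(\al)$ be the median of $u_1(\al),u_2(\al),u_3(\al)$. Define
\[
\Theta_jf=\sum_\al\theta_j(\al)\hat f(\al)z^\al,
\]
and define three tubes
\[
U_a=\{\al\in\Z_+^3:\al_c<2M_c/K\text{ for both }c\ne a\}.
\]
Observe that $\theta_j(0)=0$ and that $\theta_j=1$ outside the tubes.

Let $e_c$ be the $c$-th unit vector and suppose $\theta_j(\al+e_c)\ne\theta_j(\al)$. The difference is then at most $K/M_c$. Since the median has moved, $u_c$ has moved, and the other two values of $u$ are unequal. If $a$ is the index of the larger one, then
\begin{equation}\label{transition}
M_c/K\le\al_c<2M_c/K,\qquad\al_a>M_a/K,\qquad\al\in U_a.
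\end{equation}
For such $\al$ put
\[
\kappa_{j,c}(\al)=\frac{2K^2}{M_c}\,e^{-\al_a/M_a},
\]
and put $\kappa_{j,c}(\al)=0$ for all other $\al$.

\begin{lemma}\label{lem-step}
For every polynomial $f$,
\[
\|\Theta_j(z_cf)\|_j^2\le\|\Theta_jf\|_j^2+\sum_\al\kappa_{j,c}(\al)|\hat f(\al)|^2.
\]
\end{lemma}

\begin{proof}
First let $h$ be a polynomial with coefficients supported in $U_a$. By orthogonality of the characters of $G_j$,
\[
\|h\|_j^2=\sum_{X\in\Z^3/G_j^\perp}\Big|\sum_{\al\in X\cap U_a}\hat h(\al)(r_j\tau_j)^\al\Big|^2.
\]
By Lemma \ref{lem-group}(iii), the $a$-th coordinates of distinct points of $X\cap U_a$ differ by more than $nM_a$. So $\sum_{\al\in X\cap U_a}e^{-\al_a/M_a}\le2$, and Cauchy--Schwarz gives
\begin{equation}\label{tube}
\|h\|_j^2\le2\sum_\al|\hat h(\al)|^2e^{-\al_a/M_a}.
\end{equation}

Now $\Theta_j(z_cf)=z_c(\Theta_jf+Df)$, where $D$ multiplies $\hat f(\al)$ by $\theta_j(\al+e_c)-\theta_j(\al)$. Since $|z_c|=r_c$ on the support of $\mu_j$,
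\[
\|\Theta_j(z_cf)\|_j^2\le r_c^2\big(\|\Theta_jf\|_j+\|Df\|_j\big)^2\le\|\Theta_jf\|_j^2+\frac{r_c^2}{1-r_c^2}\|Df\|_j^2.
\]
Here $r_c^2/(1-r_c^2)\le M_c/2$. Split $Df$ into two parts according to the index $a=a(\al)$ in \eqref{transition}, and apply \eqref{tube} to each. This gives
\[
\|Df\|_j^2\le\frac{4K^2}{M_c^2}\sum|\hat f(\al)|^2e^{-\al_a/M_a},
\]
the sum being over the $\al$ with $\theta_j(\al+e_c)\ne\theta_j(\al)$. The lemma follows.
\end{proof}

A \emph{path} is a finite sequence in $\Z_+^3$ whose steps have the form $\al\to\al+e_c$. Give such a step the \emph{cost} $\sum_{j\in J}\kappa_{j,c}(\al)$. The next lemma is the reason for using the median.

\begin{lemma}\label{lem-path}
Every path has total cost at most $24n^{23}$.
\end{lemma}

\begin{proof}
By \eqref{transition}, a given $j$ contributes to at most $M_{j,c}/K$ steps in direction $c$. So it contributes at most $6K$ in all.

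Call $j$ \emph{visited} if some point $\al$ of the path has $\al_a\in W_{j,a}$ and $\al_c\in W_{j,c}$ for some pair $a\ne c$. If $j$ is not visited, then \eqref{transition} forces $\al_a>nM_{j,a}$ at every step to which $j$ contributes. In that case $j$ contributes at most $6Ke^{-n}$.

Any two points of the path are comparable in all coordinates. Hence $\pi_a$ and $\pi_c$ induce the same order on the indices visited through a given pair $\{a,c\}$. By Lemma \ref{lem-orders}, at most $3n^8$ indices are visited. The total cost is at most $6K(3n^8+n^{24}e^{-n})\le24n^{23}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-mean}]
Let $w(\al)$ be the supremum of the costs of paths starting at $\al$. Then
\[
0\le w\le24n^{23},\qquad w(\al)\ge w(\al+e_c)+\sum_j\kappa_{j,c}(\al).
\]
On polynomials consider the quadratic form
\[
\Q(f)=\sum_\al w(\al)|\hat f(\al)|^2+\sum_j\|\Theta_jf\|_j^2.
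\]
Lemma \ref{lem-step} shows that $\Q(z_cf)\le\Q(f)$. So multiplication by the coordinates defines a commuting triple $S$ of contractions on the Hilbert space obtained from $\Q$ by dividing out null vectors and completing. Also $\Q(1)=w(0)$. Apply $g(tS)$ to the vector $1$ and let $t\nearrow1$. We obtain
\[
\sum_j\|\Theta_jg\|_j^2\le24n^{23}\|g\|_\Ag^2.
\]
Since $|J|=n^{24}$, it follows that
\[
\frac1{|J|}\sum_j\Big|\int\Theta_jg\,d\mu_j\Big|\le(24/n)^{1/2}\|g\|_\Ag.
\]

On the other hand,
\[
\int(g-\Theta_jg)\,d\mu_j=\sum_{\al\in G_j^\perp\cap\Z_+^3}(1-\theta_j(\al))\hat g(\al)(r_j\tau_j)^\al.
\]
The term $\al=0$ is $g(0)$. Every other nonzero term comes from a tube $U_a$. Inside $U_a$, the $a$-th coordinates of points of $G_j^\perp$ (including $0$) are more than $nM_{j,a}$ apart. So the other terms add up to at most $6e^{-n}\|g\|_\infty$ in modulus. Finally, $(24/n)^{1/2}+6e^{-n}\le5n^{-1/2}$.
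\end{proof}

\section{Removing the test function}

Write $z=(z_1,z')$ and $\al=(\al_1,\al')$. For $N\ge1$ let
\[
g_N(z)=\sum_\al\hat g(N\al_1,\al')z^\al.
\]
Thus $g_N(z_1^N,z')$ is the average of $g(\omega z_1,z')$ over the $N$-th roots of unity $\omega$.

\begin{prop}\label{prop-remove}
Let $\Psi$ be a test function on $\D^3$ and let $0<\rho<1$. There is an $N$ such that, for all $g\in H^\infty_\Psi$, the function $z\mapsto g_N(\rho z)$ has Agler norm at most $2\|g\|_\Psi$.
\end{prop}

The main point is the following lemma.

\begin{lemma}\label{lem-fatou}
Fix $\Psi$, $0<\rho<1$ and $A\ge1$. For almost every $\zeta\in\T$ there is $\sigma_0<1$ with the following property. If $\sigma_0<\sigma<1$ and $T$ is a commuting triple with
\begin{equation}\label{stolz}
\|T_1\|\le\sigma,\qquad\|T_1-\zeta I\|\le A(1-\sigma),\qquad\|T_2\|,\|T_3\|\le\rho,
\end{equation}
then $\|\Psi(T)\|\le1$.
\end{lemma}

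\begin{proof}
Set
\[
\Phi=\begin{pmatrix}I&2\Psi\\0&I\end{pmatrix}=\sum_{\beta\in\Z_+^2}\Phi_\beta(z_1)(z')^\beta.
\]
Then $\re\Phi\ge0$, and we must show that $\re\Phi(T)\ge0$. The $\Phi_\beta$ are uniformly bounded on $\D$. For almost every $\xi\in\T$, the function $\Phi(\xi,\cdot)$ formed from their boundary values has nonnegative real part on $\D^2$.

Put $W=\re\Phi_0$ on $\T$. For $\beta\ne0$, the Fourier coefficient formula and Cauchy--Schwarz give
\[
|\ip{\Phi_\beta x}{y}|\le2\|W^{1/2}x\|\,\|W^{1/2}y\|.
\]
Let $W^{-1/2}$ denote the Moore--Penrose inverse of $W^{1/2}$, and put $X_\beta=W^{-1/2}\Phi_\beta W^{-1/2}$. Then, almost everywhere,
\begin{equation}\label{Xbeta}
\Phi_\beta=W^{1/2}X_\beta W^{1/2},\qquad\|X_\beta\|\le2,
\end{equation}
and the function $I+\sum_{\beta\ne0}X_\beta(\xi)(z')^\beta$ has nonnegative real part on $\D^2$.

The matrix $W$ need not be invertible, so we also want a holomorphic factorization. Work over the field of fractions of $H^\infty(\D)$. Choose finitely many $\Phi_\beta$, $\beta\ne0$, whose columns span the columns of all the $\Phi_\beta$, $\beta\ne0$, and whose rows span the rows. Let $u$ be their block row and $v$ their block column. There are matrices $u^-,v^-$ over the field with $uu^-u=u$ and $vv^-v=v$. For these,
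\[
\Phi_\beta=u(u^-\Phi_\beta v^-)v\qquad(\beta\ne0).
\]
Clearing the denominators of $u^-$ and $v^-$, we find a nonzero $p\in H^\infty(\D)$ and uniformly bounded holomorphic matrices $C_\beta$ with
\[
p\,\Phi_\beta=uC_\beta v\qquad(\beta\ne0).
\]
By \eqref{Xbeta}, the functions $Y_1=u^*W^{-1/2}$ and $Y_2=vW^{-1/2}$ are bounded on $\T$, and
\begin{equation}\label{Yrel}
u^*=Y_1W^{1/2},\qquad v=Y_2W^{1/2},\qquad Y_1^*C_\beta Y_2=pX_\beta.
\end{equation}

Let $\zeta$ be a Lebesgue point of $p$, $Y_1$, $Y_2$ and every $C_\beta$, at which $p(\zeta)\ne0$ and the preceding statements hold. Almost every point qualifies. Below, $o(1)$ refers to $\sigma\to1$ and is uniform over triples satisfying \eqref{stolz}.

Let $P_\xi$ be the operator Poisson kernel of $T_1$ (Lemma \ref{lem-poisson}). By that lemma, $p(T_1)=p(\zeta)I+o(1)$ and $C_\beta(T_1)=C_\beta(\zeta)\otimes I+o(1)$. So $p(T_1)$ is invertible for $\sigma$ near $1$, and
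\[
\Phi(T)=\Phi_0(T_1)+u(T_1)\,\mathcal C\,v(T_1),
\]
where, with $T'=(T_2,T_3)$,
\[
\mathcal C=p(T_1)^{-1}\sum_{\beta\ne0}C_\beta(T_1)(T')^\beta=\frac1{p(\zeta)}\sum_{\beta\ne0}C_\beta(\zeta)\otimes(T')^\beta+o(1).
\]

Given a vector $x$, define
\[
y(\xi)=\big(W(\xi)^{1/2}\otimes P_\xi^{1/2}\big)x,\qquad y_0=\int_\T\big(I\otimes P_\xi^{1/2}\big)y(\xi)\,d\xi.
\]
If $\|y\|$ is the $L^2$ norm of $y$, then $\|y\|^2=\re\ip{\Phi_0(T_1)x}{x}$. Also $\|y_0\|\le\|y\|$, because $\int P_\xi\,d\xi=I$. By \eqref{Yrel}, Cauchy--Schwarz and Lemma \ref{lem-poisson},
\[
v(T_1)x=\int_\T\big(Y_2(\xi)\otimes P_\xi^{1/2}\big)y(\xi)\,d\xi=(Y_2(\zeta)\otimes I)y_0+o(1)\|y\|.
\]
In the same way $u(T_1)^*x=(Y_1(\zeta)\otimes I)y_0+o(1)\|y\|$. With $X(z')=\sum_{\beta\ne0}X_\beta(\zeta)(z')^\beta$, the last identity in \eqref{Yrel} now gives
\[
\re\ip{\Phi(T)x}{x}=\|y\|^2+\re\ip{X(T')y_0}{y_0}+o(1)\|y\|^2.
\]
By Lemma \ref{lem-harnack}, $\re X(T')\ge-\frac{2\rho}{1+\rho}I$. The right side is therefore at least $\big(\frac{1-\rho}{1+\rho}-o(1)\big)\|y\|^2$, which is nonnegative for $\sigma$ near $1$.
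\end{proof}

To use the lemma we replace a contraction by an approximate $N$-th root close to the identity. The cyclic shift below is a discrete form of the interpolation of commuting contractions by semigroups in \cite{Da}.

\begin{proof}[Proof of Proposition \ref{prop-remove}]
Assume $\|g\|_\Psi\le1$, so that $|\hat g(\al)|\le1$. Choose $L$ with
\[
2\sum_{\al\in\Z_+^3}\rho^{\al_1+\al_2+\al_3}\sqrt{\al_1/L}\le\tfrac12.
\]
Let $S$ be a commuting triple of contractions on $\mathcal H$. On $\mathcal H^L$ define
\[
R(x_1,\dots,x_L)=(S_1x_L,x_1,\dots,x_{L-1}).
\]
For $N>L$ put $\sigma=\rho^{1/N}$ and
\[
T_1=\sigma\Big(\big(1-\tfrac LN\big)I+\tfrac LNR\Big),\qquad T_c=\rho\,(S_c\oplus\dots\oplus S_c)\quad(c=2,3).
\]
Since $1-\sigma\ge(1-\rho)/N$, the commuting triple $(\zeta T_1,T')$ satisfies \eqref{stolz} with $A=1+2L/(1-\rho)$.

Let $E_N$ be the closed set of $\zeta\in\T$ such that $\|\Psi(\zeta T_1,T')\|\le1$ for every choice of $S$. By Lemma \ref{lem-fatou}, $|E_N|\to1$. Fix $N$ with $|\T\setminus E_N|\le(1-\rho)^2/2$. By averaging, there is $\eta\in\T$ such that at most this proportion of the points $\eta\omega$, $\omega^N=1$, lie outside $E_N$.

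For $\zeta\in E_N$ we have $\|g(\zeta T_1,T')\|\le1$. For any $\zeta$, expanding in $z'$ and using von Neumann's inequality in $z_1$ bounds this norm by $(1-\rho)^{-2}$. Averaging over $\zeta=\eta\omega$ yields
\begin{equation}\label{threehalves}
\|g_N(\eta^NT_1^N,T')\|\le\tfrac32.
\end{equation}

Let $V$ be the isometry $x\mapsto L^{-1/2}(x,\dots,x)$. For integers $b,k\ge0$,
\[
V^*R^bV=\frac1L\sum_{i=0}^{L-1}S_1^{\lfloor(b+i)/L\rfloor},\qquad\text{so}\qquad\|V^*R^bV-S_1^k\|\le\frac{2|b-Lk|}L.
\]
Now $T_1^{Nk}$ is $\rho^k$ times the expectation of $R^b$, where $b$ is binomial with parameters $Nk$ and $L/N$. This $b$ has mean $Lk$ and variance at most $Lk$. Hence
\[
\|V^*T_1^{Nk}V-\rho^kS_1^k\|\le2\rho^k\sqrt{k/L}.
\]
Compress \eqref{threehalves} by $V$, using $T_cV=\rho VS_c$ for $c=2,3$. By the choice of $L$,
\[
\|g_N(\eta^N\rho S_1,\rho S_2,\rho S_3)\|\le2.
\]
Since $\eta$ does not depend on $S$, we may replace $S_1$ by $\bar\eta^NS_1$.
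\end{proof}

\section{Interpolation by Schur functions}

Let $N\ge1$. We pull the construction of Section 2 back under the map $z\mapsto(z_1^N,z')$. Put
\[
\tilde M_j=(NM_{j,1},M_{j,2},M_{j,3}),\qquad\tilde r_j=(e^{-1/\tilde M_{j,c}})_c,
\]
\[
\tilde G_j=\{\zeta\in\T^3:(\zeta_1^N,\zeta')\in G_j\}.
\]
Parts (i) and (ii) of Lemma \ref{lem-group} remain true for $\tilde G_j$ and $\tilde M_j$. For (ii), note that the $N$-th power map expands distances by at most $N$, and that distinct $N$-th roots of one number are at least $1/N$ apart.

Given rotations $\tilde\tau_j$, let $\Lambda_j=\tilde r_j\tilde\tau_j\tilde G_j$. These sets are pairwise disjoint. Let $\tilde\mu$ be the average over $j$ of their uniform probability measures. Then
\begin{equation}\label{pullback}
\int g\,d\tilde\mu=\int g_N\,d\mu,
\end{equation}
where $\mu$ is the measure of Section 2 with $\tau_j=(\tilde\tau_{j,1}^N,\tilde\tau_{j,2},\tilde\tau_{j,3})$.

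\begin{prop}\label{prop-interp}
For every $N$ there are rotations $\tilde\tau_j$ and functions $F_\lambda\in H^\infty(\D^3)$, $\lambda\in\bigcup_j\Lambda_j$, such that
\[
\sum_\lambda|F_\lambda|\le1+\frac{29}n\ \text{ on }\D^3,\qquad\int_{\T^3}\sum_\lambda|F_\lambda|\le\frac{44}n,
\]
and $F_\lambda(\lambda)\ge1-n^{-1/3}$ for all $\lambda$ outside a set of $\tilde\mu$-measure at most $64n^{-1/2}$.
\end{prop}

We start with product peak functions and remove their overlaps with outer functions of one variable. Outer functions are used for a similar purpose on the bidisk in \cite{KX}.

\begin{proof}
Take any rotations for the moment. For $\lambda=\tilde r_j\zeta\in\Lambda_j$, with $\zeta\in\T^3$, let $I_{\lambda,c}$ be the closed arc with center $\zeta_c$ and length $2n/\tilde M_{j,c}$. Let $I_\lambda=\prod_cI_{\lambda,c}$. By Lemma \ref{lem-group}, the boxes $I_\lambda$, $\lambda\in\Lambda_j$, are disjoint, and
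\begin{equation}\label{area}
\sum_{\lambda\in\Lambda_j}|I_\lambda|\le16n^{-25}.
\end{equation}
Define
\[
B_\lambda(z)=\prod_c\Big(1+n^{-1/2}\tilde M_{j,c}(1-\bar\zeta_cz_c)\Big)^{-50}.
\]
Each factor has modulus at most one on $\overline\D$, and $B_\lambda(\lambda)\ge(1+n^{-1/2})^{-150}$.

Fix $\xi\in\T^3$ and put $x_\lambda=\max_c\tilde M_{j,c}\dist(\xi_c,\zeta_c)/n$. Then $\xi\notin I_\lambda$ means $x_\lambda>1$, and in that case $|B_\lambda(\xi)|\le n^{-25}x_\lambda^{-50}$. Comparing volumes of disjoint boxes, at most $27\cdot8^l$ points of $\Lambda_j$ have $x_\lambda\le2^{l+1}$. Summing over $l\ge0$ and then over $j$, we get
\begin{equation}\label{tails}
\sum_{\lambda:\ \xi\notin I_\lambda}|B_\lambda(\xi)|\le\frac{28}n.
\end{equation}

Say that $j$ \emph{beats} $k$ if $\pi_a(j)>\pi_a(k)$ for at least two coordinates $a$. Of any two distinct indices, one beats the other. When $j$ beats $k$, fix a coordinate $c(j,k)$ such that the inequality holds in both remaining coordinates.

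For $\lambda\in\Lambda_j$, let $Z_{\lambda,c}\subset\T$ be the union of the arcs $I_{\lambda',c}$ over all $\lambda'\in\Lambda_k$ such that
\[
j\text{ beats }k,\qquad c(j,k)=c,\qquad I_{\lambda',a}\cap I_{\lambda,a}\ne\emptyset\ \text{ for both }a\ne c.
\]
Let $O_{\lambda,c}$ be the outer function which is positive at $\lambda_c$ and has modulus $n^{-25}$ on $Z_{\lambda,c}$ and modulus $1$ on the rest of $\T$. Set
\[
F_\lambda(z)=B_\lambda(z)\prod_cO_{\lambda,c}(z_c).
\]

A point $\xi\in\T^3$ lies in at most one box for each index. Suppose it lies in $I_\lambda$ and $I_{\lambda'}$, where $\lambda\in\Lambda_j$, $\lambda'\in\Lambda_k$ and $j$ beats $k$. Then $\xi_c\in Z_{\lambda,c}$ for $c=c(j,k)$. So for almost every $\xi$, all but at most one of the $\lambda$ with $\xi\in I_\lambda$ satisfy $|F_\lambda(\xi)|\le n^{-25}$. With \eqref{tails} this gives $\sum|F_\lambda|\le1+29/n$ almost everywhere on $\T^3$, and hence on $\D^3$. The integral estimate follows from \eqref{area} and \eqref{tails}.

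It remains to choose the rotations. Let $h(\lambda)$ be the sum over $c$ of the harmonic measure of $Z_{\lambda,c}$ at $\lambda_c$. Then
\[
F_\lambda(\lambda)=B_\lambda(\lambda)\,n^{-25h(\lambda)}.
\]
Choose the $\tilde\tau_j$ independently and uniformly in $\T^3$. Condition on $\tilde\tau_j$, and fix $\lambda\in\Lambda_j$, an index $k$ beaten by $j$, and a point $t\in\T$. Let $c=c(j,k)$. In both coordinates $a\ne c$, the arc $I_{\lambda,a}$ is shorter than the arcs belonging to $k$. So if $k$ contributes $t$ to $Z_{\lambda,c}$, then $\tilde\tau_k\tilde G_k$ meets a fixed box whose volume is four times that of a box belonging to $k$. By \eqref{area}, this has probability at most $64n^{-25}$.

Integrate in $t$ against harmonic measure and sum over $k$. The conditional expectation of $h(\lambda)$ is at most $64/n$. Consequently there are rotations with $\int h\,d\tilde\mu\le64/n$. For these, $h\le n^{-1/2}$ outside a set of measure at most $64n^{-1/2}$. Outside that set,
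\[
F_\lambda(\lambda)\ge(1+n^{-1/2})^{-150}\,n^{-25/\sqrt n}\ge1-n^{-1/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{finitethm}}

The order of the choices matters. First take $n$ large. The supports of all the measures $\mu$ of Section 2 then lie in one compact subset of $\D^3$. Next choose $\rho<1$ so that $|f(\rho z)-f(z)|\le1/n$ on this compact set for every Schur function $f$. Then take $N$ from Proposition \ref{prop-remove}. Finally take the rotations and the $F_\lambda$ from Proposition \ref{prop-interp}.

Let $\|g\|_\Psi\le1$. Then $g_N$ is a Schur function with $g_N(0)=g(0)$. Apply Proposition \ref{prop-mean} to $g_N(\rho z)$ and use \eqref{pullback}. This gives
\[
\Big|g(0)-\int g\,d\tilde\mu\Big|\le10n^{-1/2}+n^{-1}.
\]

Let $\Lambda$ be the set of $\lambda$ with $F_\lambda(\lambda)\ge1-n^{-1/3}$, and let $\nu$ be the normalized restriction of $\tilde\mu$ to $\Lambda$. Replacing $\tilde\mu$ by $\nu$ changes the integral by at most $128n^{-1/2}$. Divide each $F_\lambda$ by $1+29/n$. For $\max_c|z_c|\le1-\eps$, the Poisson integral gives $\sum|F_\lambda(z)|\le(2/\eps)^3\,44/n$. So (a), (b) and (c) all hold once $n$ is large enough. \qed

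\section{Proof of Theorem \ref{mainthm}}

Let $(a_l)_{l\ge1}$ be a sequence in $\D^d$ which takes each value in a countable dense set infinitely often. Let $\varphi_l$ be the product of three disk automorphisms that sends $0\in\D^3$ to the first three coordinates of $a_l$. Let $\iota_l:\D^3\to\D^d$ be $\varphi_l$ followed by appending the remaining coordinates of $a_l$. The map $\iota_l$ takes strict triples to strict $d$-tuples, so
\[
\|g\circ\iota_l\|_{\Psi\circ\iota_l}\le\|g\|_\Psi.
\]

Fix a small $\eta>0$ and put $\eta_l=2^{-l}\eta$. By Lemma \ref{lem-lens}, choose $\chi_l$ holomorphic near $\overline\D$ with
\[
\chi_l(0)=0,\qquad\chi_l(1)=1,\qquad|\chi_l|+|1-\chi_l|\le1+\eta_l\ \text{ on }\overline\D.
\]
We choose numbers $\eps_l\le\eta_l$ inductively. Apply Theorem \ref{finitethm} to $\Psi\circ\iota_l$ and $\eps_l$, and push the set and the measure forward by $\iota_l$. Call the results $\Lambda^l$ and $\nu_l$. Compose the functions with $\varphi_l^{-1}$, regard them as functions on $\D^d$ of the first three coordinates, and call them $F_\lambda$, $\lambda\in\Lambda^l$. Put
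\[
b_l=\chi_l\Big(\sum_{\lambda\in\Lambda^l}F_\lambda\Big).
\]
By (a), the inner sum is a Schur function which is within $2\eps_l$ of $1$ on $\Lambda^l$. By (b), it is as small as we like on any given compact set. So for $\eps_l$ small enough,
\begin{align*}
|1-b_l|&\le\eta_l\quad\text{on }\Lambda^l,\\
|b_l|&\le\eta_l\quad\text{on }\Lambda^1\cup\dots\cup\Lambda^{l-1}\cup(1-1/l)\overline{\D^d}.
\end{align*}
In particular the sets $\Lambda^l$ are disjoint. Let $(\lambda_i)$ list $\Lambda^1$, then $\Lambda^2$, and so on.

We prove (2) first. For $g\in H^\infty_\Psi$, part (c) gives
\[
|g(a_l)|\le\max_{\Lambda^l}|g|+\eps_l\|g\|_\Psi.
\]
Let $l\to\infty$ through the indices for which $a_l$ equals a given point $a$. We get $|g(a)|\le\limsup_i|g(\lambda_i)|$ on a dense set of points $a$, which proves (2).

For (1), the products $\Pi_l=\prod_{k>l}(1-b_k)$ converge locally uniformly and satisfy $|\Pi_l|\le e^\eta$. Since $|b_l|\le1+\eta_l-|1-b_l|$,
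\[
|b_l\Pi_l|\le|\Pi_l|-|\Pi_{l-1}|+\eta_le^\eta.
\]
Summing gives $\sum_l|b_l\Pi_l|\le e^\eta(1+\eta)$. For $\lambda\in\Lambda^l$, the function $F_\lambda b_l\Pi_l$ has modulus at least $1-2\eta$ at $\lambda$. Divide it by its value there and call the result $f_\lambda$. Then
\[
f_\lambda(\lambda)=1,\qquad\sum_\lambda|f_\lambda|\le A:=\frac{e^\eta(1+\eta)}{1-2\eta}.
\]
The map $w\mapsto\sum_iw_if_{\lambda_i}$ from $\ell^\infty$ to $H^\infty(\D^d)$ has norm at most $A$. Followed by restriction to the sequence, it is within $A-1$ of the identity on $\ell^\infty$. Inverting this operator, we obtain (1) with constant $A/(2-A)$. This tends to $1$ as $\eta\to0$. \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{mainthm}(1) there is a Schur function $f$ with $f(\lambda_1)\ne0$ and $f(\lambda_i)=0$ for $i\ge2$. By Theorem \ref{mainthm}(2), an element of $H^\infty_\Psi$ vanishing at all the $\lambda_i$, $i\ge2$, is zero. This proves (1).

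For (2), take $f_0$ with $\|f_0\|_\infty\le1+\eps$, $f_0(\lambda_1)=1$ and $f_0(\lambda_i)=-1$ for $i\ge2$. Let $g\in H^\infty_\Psi$ and $\delta=\|f_0-g\|_\infty$. Theorem \ref{mainthm}(2), applied to $g+1$, gives $|g(\lambda_1)+1|\le\delta$. Also $|g(\lambda_1)-1|\le\delta$, so $\delta\ge1$. The Schur function $f_0/(1+\eps)$ is the one we want.

For (3), note that $\{g:\|g\|_\Psi\le C\}$ is compact for locally uniform convergence. If it contained an interpolant of $f$ on $\lambda_1,\dots,\lambda_k$ for every $k$, it would contain one on the whole sequence, which is impossible. If it contained every polynomial of supremum norm at most one, it would contain the Fej\'er means of $f$, and hence $f$ itself.
\end{proof}

\section{Functional Calculus Appendix}

We collect the elementary facts quoted above.

\begin{lemma}\label{lem-hered}
If a holomorphic function $g$ satisfies \eqref{testdecomp}, then $\|g\|_\Psi\le C$.
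\end{lemma}

\begin{proof}
Write each $\Gamma_j$ as a sum of terms $h(z)\overline{h(\zeta)}$ with $h$ holomorphic. Expand \eqref{testdecomp} in power series and replace $z^\al\bar\zeta^\beta$ by $T^\al(T^\beta)^*$. If $T$ is strict and $\|\Psi(T)\|\le1$, every term on the right becomes a positive operator. So $g(T)g(T)^*\le C^2I$.
\end{proof}

\begin{lemma}\label{lem-poisson}
For an operator $T$ with $\|T\|<1$ and $\xi\in\T$, let
\[
P_\xi=(I-\xi T^*)^{-1}(I-T^*T)(I-\bar\xi T)^{-1}.
\]
Then $P_\xi\ge0$, and $h(T)=\int_\T h(\xi)\otimes P_\xi\,d\xi$ for every bounded holomorphic matrix function $h$ on $\D$. If $\zeta\in\T$ is a Lebesgue point of a bounded measurable matrix function $Y$ and $A\ge1$, then
\[
\int_\T\|Y(\xi)-Y(\zeta)\|^k\,\|P_\xi\|\,d\xi\to0\qquad(k=1,2)
\]
as $\sigma\to1$, uniformly over $T$ with $\|T\|\le\sigma$ and $\|T-\zeta I\|\le A(1-\sigma)$.
\end{lemma}

\begin{proof}
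The integral formula follows from the expansion
\[
P_\xi=I+\sum_{k\ge1}\big(\bar\xi^kT^k+\xi^kT^{*k}\big).
\]
For the limit, we have $\|I-T^*T\|\le2A(1-\sigma)$. The norm of $(\xi I-T)^{-1}$ is at most $1/(1-\sigma)$, and it is at most $2/|\xi-\zeta|$ when $|\xi-\zeta|\ge2A(1-\sigma)$. In either case it is at most $3A/|\xi-\sigma\zeta|$. So $\|P_\xi\|$ is at most $18A^3$ times the scalar Poisson kernel at $\sigma\zeta$, and the usual Lebesgue point theorem applies.
\end{proof}

\begin{lemma}\label{lem-harnack}
Let $X$ be a holomorphic matrix function on $\D^2$ with $X(0)=0$ and $I+\re X\ge0$. If $T_2,T_3$ commute and have norm at most $\rho<1$, then $\re X(T_2,T_3)\ge-\frac{2\rho}{1+\rho}I$.
\end{lemma}

\begin{proof}
Harnack's inequality on complex lines through $0$ gives this bound at the points of $\rho\overline{\D^2}$. By And\^o's theorem \cite{An}, the pair $(T_2/\rho,T_3/\rho)$ dilates to commuting unitaries. Apply the spectral theorem and compress.
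\end{proof}

The next device is familiar from Bishop's work on peak points.

\begin{lemma}\label{lem-lens}
For $\eta>0$ there is $\chi$ holomorphic near $\overline\D$ with $\chi(0)=0$, $\chi(1)=1$ and $|\chi|+|1-\chi|\le1+\eta$.
\end{lemma}

\begin{proof}
Let $\phi$ map $\D$ conformally onto the ellipse $\{|w|+|1-w|<1+\eta\}$, with $\phi(0)=0$. Take $\chi(z)=\phi(\phi^{-1}(1)z)$.
\end{proof}

\begin{lemma}\label{lem-infinite}
There are Schur functions $\psi_i$ on $\D^d$, converging uniformly to $1$, such that any strict tuple with $\|\psi_i(T)\|\le1$ for all $i$ satisfies $\|g(T)\|\le\|g\|_\infty$ for all $g\in H^\infty(\D^d)$.
\end{lemma}

\begin{proof}
Take polynomials $p_i$ with $\|p_i\|_\infty<1$ which are dense among Schur functions for locally uniform convergence. Put $\psi_i=(t_i-p_i)/(1-t_ip_i)$, where $t_i\nearrow1$ fast enough that $\psi_i\to1$ uniformly. If $\psi_i(T)$ is a contraction, then so is its M\"obius transform $p_i(T)$.
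\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} J. Agler, \emph{On the representation of certain holomorphic functions defined on a polydisc}, Oper. Theory Adv. Appl. 48, Birkh\"auser, 1990, 47--66.

\bibitem{AM01} J. Agler and J. E. McCarthy, \emph{Interpolating sequences on the bidisk}, Internat. J. Math. 12 (2001), 1103--1114.

\bibitem{AM02} J. Agler and J. E. McCarthy, \emph{Pick interpolation and Hilbert function spaces}, Grad. Stud. Math. 44, Amer. Math. Soc., 2002.

\bibitem{AT} C.-G. Ambrozie and D. Timotin, \emph{A von Neumann type inequality for certain domains in $\C^n$}, Proc. Amer. Math. Soc. 131 (2003), 859--869.

\bibitem{An} T. And\^o, \emph{On a pair of commutative contractions}, Acta Sci. Math. (Szeged) 24 (1963), 88--90.

\bibitem{BB} J. A. Ball and V. Bolotnikov, \emph{Realization and interpolation for Schur--Agler-class functions on domains with matrix polynomial defining function in $\C^n$}, J. Funct. Anal. 213 (2004), 45--87.

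\bibitem{BG} J. A. Ball and M. Guerra Huam\'an, \emph{Test functions, Schur--Agler classes and transfer-function realizations: the matrix-valued setting}, arXiv:1109.3795.

\bibitem{BBH} P. Beame, E. Blais and D.-T. Huynh-Ngoc, \emph{Longest common subsequences in sets of permutations}, arXiv:0904.1615.

\bibitem{BCL} B. Berndtsson, S.-Y. A. Chang and K.-C. Lin, \emph{Interpolating sequences in the polydisc}, Trans. Amer. Math. Soc. 302 (1987), 161--169.

\bibitem{Bi} A. Biswas, \emph{Schur--Agler class and Carath\'eodory extremal functions}, arXiv:2510.17658.

\bibitem{Da} R. Dahya, \emph{Interpolation and non-dilatable families of $C_0$-semigroups}, Banach J. Math. Anal. 18 (2024).

\bibitem{Dr} M. A. Dritschel, \emph{Realizations via preorderings with application to the Schur class}, arXiv:1503.01319.

\bibitem{DM} M. A. Dritschel and S. McCullough, \emph{Test functions, kernels, realizations and interpolation}, arXiv:math/0612608.

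\bibitem{GKVW} A. Grinshpan, D. S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov and H. J. Woerdeman, \emph{Classes of tuples of commuting contractions satisfying the multivariable von Neumann inequality}, J. Funct. Anal. 256 (2009), 3035--3054.

\bibitem{Ha23} M. Hartz, \emph{On von Neumann's inequality on the polydisc}, arXiv:2311.14548.

\bibitem{KX} S. V. Kislyakov and Q. Xu, \emph{Real interpolation and singular integrals}, St. Petersburg Math. J. 8 (1997), 593--615.

\bibitem{Kn} G. Knese, \emph{Kernel decompositions for Schur functions on the polydisk}, Complex Anal. Oper. Theory 5 (2011), 1093--1111.

\bibitem{Va} N. Th. Varopoulos, \emph{On an inequality of von Neumann and an application of the metric theory of tensor products to operators theory}, J. Funct. Anal. 16 (1974), 83--100.

\bibitem{VN} \emph{Von Neumann inequality cannot hold up to a universal constant for commuting triples}, preprint, arXiv:2612.33651.

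\end{thebibliography}

\end{document}
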